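\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,mathrsfs,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Sph{\mathbb{S}^2}
\newcommand\Cscr{\mathscr{C}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\Pcal{\mathcal{P}}
\newcommand\be{\mathbf{e}}
\newcommand\dist{\mathrm{dist}}
\newcommand\diam{\mathrm{diam}\,}
\newcommand\tr{\mathrm{tr}}
\newcommand\wt{\widetilde}
\newcommand\di{\partial}
\newcommand\dibar{\overline\partial}

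\begin{document}

\begin{center}
{\bf\LARGE The Calabi--Yau problem\\[1mm] for anisotropic minimal surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.8cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We prove that every smooth elliptic integrand on $\R^3$ admits a complete bounded immersed anisotropic minimal disc. The integrand need not be even, symmetric, or close to the area. More precisely, every compact anisotropic minimal surface with boundary is a uniform limit of complete ones, and every open orientable surface has a complete proper anisotropic minimal immersion into any convex domain. The same holds for all elliptic equations $\tr(A(\nu)S)=0$ relating the normal $\nu$ and the shape operator $S$, whether variational or not. The main tool is a substitute for the L\'opez--Ros deformation.

\vspace*{0.1cm}
\noindent{\bf Keywords}\hspace*{0.1cm}
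anisotropic minimal surfaces, elliptic integrands, Calabi--Yau problem, proper immersions, generalized analytic functions.
}
\end{quote}

\section{Calabi's question for elliptic integrands}\label{sec:intro}

A surface energy which depends on the direction of the tangent plane is described by an {\em elliptic integrand}. This is a smooth positive function $\Phi$ on $\R^3\setminus\{0\}$, positively homogeneous of degree one, whose Hessian $D^2\Phi(n)$ is positive definite on $n^\perp$ for every unit vector $n\in\Sph$. Let $X\colon M\to\R^3$ be an immersion of an oriented surface, with Gauss map $g\colon M\to\Sph$ and shape operator $S=dg\circ dX^{-1}$. Its energy is $\int_M\Phi(g)\,d\mathrm{Area}$. The stationary points are the {\em anisotropic minimal surfaces}, and they are characterized by the equation $\tr(D^2\Phi(g)S)=0$. The variational origin of this equation will play no role, so we work in a larger class.

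\begin{definition}\label{def:A}
Let $A$ be a smooth field of positive definite symmetric endomorphisms $A(n)$ of the planes $n^\perp$, $n\in\Sph$. An immersion $X$ of an oriented surface is {\em $A$-minimal} if
\begin{equation}\label{eq:A}
	\tr\bigl(A(g)\,S\bigr)=0.
\end{equation}
It is {\em complete} if the induced Riemannian metric is complete.
\end{definition}

For $A=\mathrm{Id}$ we recover minimal surfaces. Much of their rigidity survives in the anisotropic setting: Bernstein's theorem and various gradient and curvature estimates were extended by Finn \cite{Finn}, Jenkins \cite{Jenkins}, Simon \cite{Simon} and White \cite{White}. Less is known about the existence of complete examples. The standard ones, such as the anisotropic catenoids, rely on symmetries of the integrand (see Koiso and Palmer \cite{KP}).

Calabi \cite{Calabi} conjectured that a complete minimal surface in $\R^3$ is unbounded, and that a nonflat one has unbounded projection to every line. The second statement was disproved by Jorge and Xavier \cite{JX}, and the first by Nadirashvili \cite{N}. The subsequent work on what is now called the Calabi--Yau problem led to the following result.

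\begin{theorem}[\cite{N,MM,MN,Alarcon,FMM,ADFL}]\label{th:classical}
Every minimal immersion of a compact bordered surface in $\R^3$ is a uniform limit of continuous maps which are complete minimal immersions in the interior. Every open orientable surface admits a complete proper minimal immersion into any convex domain in $\R^3$.
\end{theorem}

An account of this subject is given in \cite{AFL}. For recent work on embedded surfaces and on hypersurfaces, see \cite{AM,Hyp,TXY}.

The known proofs of Theorem \ref{th:classical} rest on the Weierstrass representation by holomorphic data, either through the L\'opez--Ros deformation \cite{LR} or through the Riemann--Hilbert problem for null curves \cite{ADFL}. Neither is available for the equation (\ref{eq:A}). A perturbation argument does not help, even for $A$ close to the identity, because the surfaces in question have unbounded curvature. As far as we know, Calabi's question has remained open for every integrand which does not reduce to the area by a linear change of coordinates and the addition of a linear function. We answer it for all $A$.

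\begin{theorem}\label{th:complete}
Let $A$ be as in Definition \ref{def:A}, and let $M$ be a compact connected oriented surface with nonempty boundary $bM$. Every $A$-minimal immersion $X\colon M\to\R^3$ can be approximated uniformly on $M$ by continuous maps $M\to\R^3$ whose restrictions to $\mathring M=M\setminus bM$ are complete $A$-minimal immersions.
\end{theorem}

Since a flat disc is $A$-minimal, we obtain the anisotropic version of Nadirashvili's theorem.

\begin{corollary}\label{cor:disc}
For every elliptic integrand on $\R^3$, the unit ball contains a complete immersed anisotropic minimal disc.
\end{corollary}

Our second result extends the other half of Theorem \ref{th:classical}. It is also an approximation theorem of Runge type for the equation (\ref{eq:A}).

\begin{theorem}\label{th:proper}
Let $A$ be as in Definition \ref{def:A}, let $\Omega\subset\R^3$ be a convex domain, and let $R$ be an open connected oriented surface. There is a complete proper $A$-minimal immersion $R\to\Omega$.

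Moreover, let $M\subset R$ be a connected smoothly bounded compact domain such that $R\setminus M$ has no relatively compact component. Then every $A$-minimal immersion from a neighborhood of $M$ into $\Omega$ can be approximated smoothly on $M$ by complete proper $A$-minimal immersions $R\to\Omega$.
\end{theorem}

Both theorems follow from Proposition \ref{prop:main}, which moves a boundary arc far away within planes orthogonal to a given vector $\be$ and hardly changes the rest of the surface. In the classical case this is done by the L\'opez--Ros deformation: one multiplies the Gauss map by a holomorphic function furnished by Runge's theorem, and keeps the harmonic height function $f=\langle X,\be\rangle$.

For a general $A$ the Gauss map is still holomorphic in suitable complex structures. However, $f$ now satisfies an equation which involves the derivative of the Gauss map, and Runge's theorem gives no control of this derivative. The key observation is that the equation can be put in divergence form, with coefficients that depend only on the {\em value} of the Gauss map and with ellipticity constants that depend only on $A$ (Lemma \ref{lem:sigma} and Proposition \ref{prop:height}). An arbitrarily violent change of the Gauss map on a set of small area therefore has a small effect on $f$.

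Once Proposition \ref{prop:main} is available, we follow geometric schemes from the classical theory. Completeness comes from Nadirashvili's use of Pythagoras' theorem \cite{N}, in the form adapted to uniform approximation in \cite{MN,ADFL}. Properness comes from the method of Alarc\'on and L\'opez \cite{AL1,AL2}.

\begin{remark}\label{rem:scope}
Already for $A=\mathrm{Id}$, the disc in Corollary \ref{cor:disc} cannot be embedded \cite{CM}, and Theorem \ref{th:proper} fails for some nonconvex domains \cite{MMN}. In contrast to \cite{ADFL}, we control the topology of the surfaces but not their conformal structure.

If $\Phi$ is an elliptic integrand on $\R^{k+3}$, apply Corollary \ref{cor:disc} to $\Phi|_{\R^3}$ and take the product with $\R^k$. This gives a complete anisotropic minimal hypersurface with three bounded coordinates. We do not construct bounded hypersurfaces for $k>0$.
\end{remark}

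\section{The Gauss map and the height functions}\label{sec:gauss}

This section develops the representation of $A$-minimal surfaces which replaces that of Weierstrass.

The field $A$ is fixed throughout. Surfaces are connected and oriented, and reparametrizations preserve the orientation. A compact bordered surface $M$ is regarded as a domain in an open surface, and an $A$-minimal immersion of $M$ is understood to be defined on a neighborhood of $M$. This is no restriction in Theorem \ref{th:complete}, since we may first shrink $M$ slightly. Approximation on a compact set refers to the $\Cscr^\infty$ topology unless it is called uniform. We write $\dist_X$ for the distance induced by $X$ on $M$, and we call $X$ {\em nonflat} if its Gauss map is nonconstant. The scalar product $\langle\cdot,\cdot\rangle$ is extended bilinearly to $\C^3$, and $2\di f=df+\imath\,d^cf$.

We shall use the following classical facts.
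\begin{itemize}
\item[(F1)] {\em The similarity principle} \cite[Chap.\ III]{Vekua}. If $m\in W^{1,4}_{\rm loc}$ satisfies $|m_{\bar z}|\le C|m|$ on a disc, then $m=m_0\exp s$, where $m_0$ is holomorphic and $s$ is continuous and bounded in terms of $C$ and the disc.
\item[(F2)] {\em Interior estimates} \cite[Theorems 8.24 and 8.32, Corollary 8.36]{GT}. Let $a$ be a bounded, uniformly elliptic, possibly nonsymmetric matrix field. A weak solution of $\mathrm{div}(a\nabla u)=0$ satisfies interior H\"older estimates in terms of its $L^2$ norm and the bounds on $a$. Where $a$ is H\"older continuous, the same holds for $\nabla u$, with constants which also depend on the H\"older norm of $a$.
\item[(F3)] {\em Quasiregular maps} \cite[Chaps.\ 3 and 5]{AIM}. A uniformly bounded family of $K$-quasiregular maps on a plane domain is normal. Its limits are $K$-quasiregular, and a nonconstant quasiregular map has discrete fibres.
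\item[(F4)] {\em Unique continuation} \cite[Sec.\ 17.2]{Hormander}. A solution of a second order linear elliptic equation with smooth real coefficients on a connected surface vanishes identically if it vanishes on a nonempty open set.
\end{itemize}

\begin{lemma}\label{lem:max}
If $X$ is $A$-minimal and $\varphi\colon\R^3\to\R$ is smooth with positive definite Hessian, then $\varphi\circ X$ has no interior local maximum.
\end{lemma}

\begin{proof}
The Hessian of $\varphi\circ X$ equals $D^2\varphi|_{g^\perp}-\langle D\varphi,g\rangle S$. By (\ref{eq:A}), its product with $A(g)$ has positive trace.
\end{proof}

For $n\in\Sph$ consider the complex lines
\[
	L^0_n=\{v-\imath\,n\times v: v\in n^\perp\},\qquad L_n=A(n)^{1/2}L^0_n .
\]
We have $n^\perp\otimes\C=L_n\oplus\overline{L_n}$. Let $\Sigma$ be the sphere $\Sph$ with the complex structure given by the metric $\langle A\,\cdot,\cdot\rangle$ and the negative orientation. A local coordinate $w$ is holomorphic on $\Sigma$ precisely when the position vector $n=n(w)$ satisfies $A^{1/2}n_{\bar w}\in L^0_n$. By uniformization, $\Sigma$ is biholomorphic to $\C\cup\{\infty\}$.

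\begin{lemma}\label{lem:gauss}
Let $R$ be a Riemann surface, and let $g\colon R\to\Sigma$ and $X\colon R\to\R^3$ be smooth maps such that $X_z\in L_g\setminus\{0\}$ in every holomorphic coordinate $z$. Then $X$ is an immersion with Gauss map $g$, and it is $A$-minimal if and only if $g$ is holomorphic.
\end{lemma}

\begin{proof}
The hypothesis says that $X_x,X_y$ is a positive basis of $g^\perp$ which is conformal for the metric $\langle A^{-1}\cdot,\cdot\rangle$. This gives the first claim. Write $X_z=A^{1/2}\xi$ with $\xi\in L^0_g$, and let $S'=A^{1/2}SA^{1/2}$. Since $S'$ is symmetric,
\[
	A^{1/2}g_z=S'\xi=\tfrac12(\tr\,S')\,\xi+c\,\bar\xi\quad\text{for some } c\in\C.
\]
The map $g$ is holomorphic if and only if this vector lies in $\overline{L^0_g}$, which means that $\tr\,S'=\tr(AS)=0$.
\end{proof}

Every immersion $X$ with Gauss map $g$ satisfies the hypothesis of Lemma \ref{lem:gauss} in the complex structure defined by the metric $\langle A(g)^{-1}dX,dX\rangle$. Hence the $A$-minimal immersions are exactly the primitives of exact forms $2\Re\phi$, where $g$ is holomorphic and $\phi$ is a nowhere vanishing $(1,0)$-form with values in $L_g$. For fixed $g$ the condition $d\,\Re\phi=0$ is linear, as in the classical hodograph method. We now write it out.

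In a holomorphic chart $w$ on $\Sigma$, the vector $\ell=A\,n_{\bar w}$ spans $L_n$. Since $\langle\ell_{\bar w},n\rangle=-\langle An_{\bar w},n_{\bar w}\rangle=0$, there are smooth functions $a_1,a_2$ such that
\begin{equation}\label{eq:ell}
	\ell_{\bar w}=a_1\ell+a_2\bar\ell .
\end{equation}
Let $g$ be holomorphic, and write $g'$ for the derivative of $w\circ g$. A form $\Re(F\,dz)$ is closed if and only if $F_{\bar z}$ is real. For $\phi=m\,\ell(g)\,dz$ this becomes
\begin{equation}\label{eq:m}
	m_{\bar z}+a_1(g)\,\overline{g'}\,m=\overline{a_2(g)}\,g'\,\overline m .
\end{equation}

Fix a unit vector $\be$ and set $\Sigma^*=\Sigma\setminus\{\pm\be\}$. For $n\in\Sigma^*$ let $\lambda(n)$ be the unique vector in $L_n$ with $\langle\lambda(n),\be\rangle=1$. Locally $\lambda=\ell/\kappa$ with $\kappa=\langle\ell,\be\rangle$. By (\ref{eq:ell}) we have $\kappa_{\bar w}=a_1\kappa+a_2\bar\kappa$, and therefore
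\begin{equation}\label{eq:lambda}
	\dibar\lambda=(\bar\lambda-\lambda)\,\beta,\qquad
	\beta=\beta_0\,d\bar w,\quad \beta_0=a_2\,\bar\kappa/\kappa .
\end{equation}
The $(0,1)$-form $\beta$ is globally defined and smooth on $\Sigma^*$. Although $\lambda$ blows up at $\pm\be$, we have $|\beta_0|=|a_2|$, so $\beta$ is bounded by a constant depending only on $A$. This allows us to find a bounded scalar solution of the equation satisfied by $\lambda$.

\begin{lemma}\label{lem:sigma}
There is a function $\sigma=\psi-\imath\rho\in W^{1,4}(\Sigma)$, with $\psi$ and $\rho$ real, such that
\begin{equation}\label{eq:sigma}
	\dibar\sigma=(\bar\sigma-\sigma)\,\beta,\qquad |\sigma|\le C_1,\qquad \rho\ge 1/C_1,
\end{equation}
where $C_1$ depends only on $A$. It is H\"older continuous on $\Sigma$ and smooth on $\Sigma^*$.
\end{lemma}

\begin{proof}
On the sphere, $\dibar$ maps $W^{1,4}$ onto the space of $(0,1)$-forms of class $L^4$, with kernel $\C$. The real linear operator $\sigma\mapsto\dibar\sigma-(\bar\sigma-\sigma)\beta$ is a compact perturbation of it, so its kernel $E$ has real dimension at least $2$.

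Any $\sigma\in E$ satisfies $\dibar\sigma=\sigma\omega$ for some form $\omega$ with $|\omega|\le2|\beta|$. Solve $\dibar s=\omega$ with $\sup|s|$ bounded in terms of $A$. Then $\sigma\exp(-s)$ is holomorphic, hence constant. This gives
\begin{equation}\label{eq:harnack}
	\max|\sigma|\le C_1\min|\sigma|\qquad\text{for all }\sigma\in E.
\end{equation}
The real valued elements of $E$ are exactly the real constants. Hence there are $\sigma\in E$ and $n_0\in\Sigma$ with $\sigma(n_0)=-\imath$, and then $|\sigma|\le C_1$. Given $n\in\Sigma$, the function $\sigma-\Re\sigma(n)\in E$ has modulus $|\rho(n)|$ at $n$ and modulus at least $1$ at $n_0$. Thus $|\rho(n)|\ge1/C_1$ by (\ref{eq:harnack}), and $\rho>0$ by continuity. The last statement follows from the Sobolev embedding and elliptic regularity.
\end{proof}

\begin{proposition}\label{prop:height}
Let $g\colon R\to\Sigma^*$ be holomorphic and let $f\colon R\to\R$ be smooth. The following conditions are equivalent:
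\begin{itemize}
\item[(a)] the form $2\Re(\lambda(g)\,\di f)=\Re\lambda(g)\,df-\Im\lambda(g)\,d^cf$ is closed;
\item[(b)] $P_gf:=\bigl(f_{z\bar z}-2\Re(\beta_0(g)\,\overline{g'}f_z)\bigr)\,dx\wedge dy=0$;
\item[(c)] the form $2\Re(\sigma(g)\,\di f)=\psi(g)\,df+\rho(g)\,d^cf$ is closed.
\end{itemize}
\end{proposition}

\begin{proof}
If $\tau$ denotes $\lambda$ or $\sigma$, then (\ref{eq:lambda}) and (\ref{eq:sigma}) give
\[
	\Im\bigl((\tau(g)f_z)_{\bar z}\bigr)=\Im\tau(g)\cdot\bigl(f_{z\bar z}-2\Re(\beta_0(g)\,\overline{g'}f_z)\bigr).
\]
In both cases $\Im\tau$ has no zeros.
\end{proof}

Condition (c) is the divergence form equation
\[
	(\rho f_x+\psi f_y)_x+(\rho f_y-\psi f_x)_y=0,
\]
whose ellipticity constants are independent of $g$ and $\be$. We shall also use (b) and (c) when $g\colon R\to\Sigma$ has $\pm\be$ as regular values. Then $P_g$ has locally bounded coefficients and $\sigma(g)\in W^{1,4}_{\rm loc}$. A weak solution of (c) is of class $\Cscr^1$ by (F2), and dividing the equation by $\rho(g)$ shows that its Laplacian lies in $L^4_{\rm loc}$. So the weak solutions of (c) are exactly the $W^{2,4}_{\rm loc}$ solutions of (b).

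On a simply connected domain, a solution $f$ of (c) has a conjugate function $f^*$ with $df^*=\psi(g)\,df+\rho(g)\,d^cf$. As is usual for equations in divergence form (see \cite[Chap.\ 16]{AIM}), we consider the map $\zeta=f+\imath f^*$. It is $K$-quasiregular, with $K$ depending only on $C_1$. For $n\in\Sigma^*$ define a real linear map $T(n)\colon\C\to n^\perp$ by
\[
	T(n)\bigl(x+\imath(\psi(n)x+\rho(n)y)\bigr)=x\,\Re\lambda(n)-y\,\Im\lambda(n).
\]
If $\di X=\lambda(g)\,\di f$, then
\begin{equation}\label{eq:T}
	dX=T(g)\circ d\zeta,\qquad
	C_0^{-1}|\xi|\le|n\times\be|\,|T(n)\xi|\le C_0|\xi|\quad(\xi\in\C),
\end{equation}
where $C_0\ge1$ depends only on $A$. To see the inequalities, note that $\Re\lambda$ and $\Im\lambda$ are orthogonal and of a common length $r$ in the metric $\langle A^{-1}\cdot,\cdot\rangle$. The functional $\langle\cdot,\be\rangle$ takes the values $1$ and $0$ on them, so its norm on $n^\perp$ in this metric is $1/r$. Its Euclidean norm is $|n\times\be|$.

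\begin{example}
For $A=\mathrm{Id}$ we have $\beta=0$ and $\sigma=-\imath$. Then $f$ is harmonic, $\zeta$ is holomorphic, and $\di X=\lambda(g)\,\di f$ is the Weierstrass formula. Replacing $g$ by $g\exp h$ while keeping $f$ is the L\'opez--Ros deformation.
\qed
\end{example}

\section{Deformations with an almost fixed height function}\label{sec:deform}

We now prove the central result of the paper.

\begin{proposition}\label{prop:main}
There is a constant $c_0\in(0,1)$, depending only on $A$, with the following property. Let $X\colon M\to\R^3$ be a nonflat $A$-minimal immersion of a compact bordered surface, with Gauss map $g$. Let $I\subset bM$ be a compact arc and $U\subset M$ a relatively open neighborhood of $I$. Let $\be$ be a unit vector such that $\pm\be$ are regular values of $g$ on $M$ and $|g\times\be|>\theta>0$ on $I$. Given $\epsilon>0$ and $\Lambda>0$, there is a nonflat $A$-minimal immersion $\wt X\colon M\to\R^3$ such that
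\begin{itemize}
\item[(i)] $\wt X$ approximates $X$ as closely as desired on $M\setminus U$,
\item[(ii)] $|\langle\wt X-X,\be\rangle|<\epsilon$ on $M$,
\item[(iii)] $\dist_{\wt X}(p,q)\ge c_0\theta\,\dist_X(p,q)-\epsilon$ for all $p,q\in M$, and
\item[(iv)] every path in $M$ from $M\setminus U$ to $I$ has a subpath in $U$ whose image under $\wt X$ has diameter greater than $\Lambda$.
\end{itemize}
\end{proposition}

By Sard's theorem, almost every $\be$ satisfies the hypotheses for some $\theta>0$.

We first fix the notation. Let $R$ be an open collar neighborhood of $M$ on which $X$ is $A$-minimal, with the complex structure in which $g$ is holomorphic. We take $R$ so small that $Z=g^{-1}(\{\pm\be\})$ is a finite subset of $M$. Let $N\subset R$ be a compact collar neighborhood of $M$. We identify $\Sigma$ with $\C\cup\{\infty\}$ so that $\be=0$ and $-\be=\infty$. The function $f=\langle X,\be\rangle$ satisfies $P_gf=0$, and $\di X=\lambda(g)\,\di f$ on $R\setminus Z$.

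Choose a bouquet $C\subset\mathring M\setminus Z$ of piecewise smooth loops $\gamma_1,\ldots,\gamma_l$ which is a spine of $M$. (If $M$ is a disc, let $C=\emptyset$.) Every component of $R\setminus C$ meets $R\setminus N$. Since $g$ is an open map, we may assume that each $\gamma_i$ contains a smooth arc which misses the other loops and whose image under $g$ lies in no great circle. For a real function $u$ of class $\Cscr^1$ near $C\cup Z$, set
\[
	\Pcal_g(u)=\Bigl(\bigl(du(z)\bigr)_{z\in Z},\ \Bigl(\int_{\gamma_i}2\Re(\lambda(g)\,\di u)\Bigr)_{i=1}^l\Bigr)
	\in V:=\bigoplus_{z\in Z}T_z^*R\ \oplus\ (\be^\perp)^l .
\]
The periods lie in $\be^\perp$ because the $\be$-component of the integrand is $du$. Clearly $\Pcal_g(f)=0$. The following lemma is proved by the duality argument of Lax \cite{Lax} and Malgrange \cite{Malgrange}.

\begin{lemma}\label{lem:onto}
The map $\Pcal_g$ sends $\{u\in W^{2,4}(N): P_gu=0\}$ onto $V$.
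\end{lemma}

\begin{proof}
Let $\mu$ be a linear functional on $V$ such that $\mu\circ\Pcal_g$ vanishes on the kernel of $P_g$. We must show that $\mu=0$.

The operator $P_g\colon W^{2,4}(N)\to L^4(N)$ is onto, since it has bounded first order coefficients and no term of order zero \cite[Theorem 9.15]{GT}. Hence there is $v\in L^{4/3}(N)$ with
\[
	\mu(\Pcal_g(u))=\int_Nv\,P_gu\qquad\text{for all }u\in W^{2,4}(N).
\]
Extend $v$ by zero to $R$. It solves the adjoint equation on $R\setminus(C\cup Z)$, where the coefficients are smooth. By elliptic regularity and (F4) it vanishes there. Thus $v=0$ almost everywhere, and $\mu(\Pcal_g(u))=0$ for every smooth function $u$.

Functions supported near a point of $Z$ show that the corresponding component of $\mu$ vanishes. Let $\mu_i\in\be^\perp$ be the component corresponding to $\gamma_i$. Take functions $u$ supported near the chosen arc of $\gamma_i$ which vanish on $\gamma_i$ and have arbitrary normal derivative. They show that $\langle\mu_i,\Im\lambda(g)\rangle=0$ along this arc. The vector $\Im\lambda(g)$ is a nonzero multiple of $g\times\be$, so $g$ is orthogonal to $\be\times\mu_i$ on the arc. By the choice of the arc, $\mu_i=0$.
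\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Lemma \ref{lem:onto} there are solutions $u^1,\ldots,u^d\in W^{2,4}(N)$ of $P_gu=0$ whose images under $\Pcal_g$ form a basis of $V$. Put $u^0=f$.

Choose a smoothly bounded closed disc $D\subset\mathring N$ such that $I\subset\mathring D$, $D\cap M\subset U$, and $|g\times\be|>\theta$ on $D$. Choose an arc $J\subset N$ from a point of $I$ to $bN$ which meets $M$ only at its initial point. Let $\chi\colon N\to[0,1]$ be a smooth function which equals $1$ on an open collar neighborhood $M_1$ of $M$ and satisfies $J\cap\mathrm{supp}\,\chi\subset\mathring D$. Then
\[
	\Gamma=I\cup(J\cap\mathrm{supp}\,\chi)
\]
is a compact subset of $\mathring D$ of measure zero, and $\Gamma\cap M=I$.

Let $W_1\supset W_2\supset\cdots$ be a basis of connected open neighborhoods of $I\cup J$ in $R$. Denote by $\Hcal_k$ the set of holomorphic functions $h$ on $R$ with $|h|<1/k$ on $N\setminus W_k$. Nothing is assumed about $h$ on $W_k$. Set
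\[
	g_h=g\exp h,\qquad \sigma_h=\psi_h-\imath\rho_h=\chi\,\sigma(g_h)+(1-\chi)\,\sigma(g).
\]
In Steps 1--3, limits are taken along an arbitrary sequence $h=h_k\in\Hcal_k$ as $k\to\infty$. The conclusions therefore hold uniformly for $h\in\Hcal_k$ when $k$ is large.

\smallskip
\noindent{\em Step 1: The new height function.}
Consider on $N$ the equation
\begin{equation}\label{eq:h}
	d\bigl(\psi_h\,du+\rho_h\,d^cu\bigr)=0 .
\end{equation}
We have $|\sigma_h|\le C_1$ and $\rho_h\ge1/C_1$. On compact subsets of $\mathring N\setminus\Gamma$, the functions $\sigma_h$ converge to $\sigma(g)$ with uniformly bounded H\"older norms, and the convergence is smooth away from $Z$.

By the Lax--Milgram lemma, (\ref{eq:h}) has a unique weak solution $u^i_h$ with $u^i_h-u^i\in W^{1,2}_0(N)$. Testing the equations for $u_h^i$ and $u^i$ with their difference gives
\[
	\|d(u^i_h-u^i)\|_{L^2}\le C_1\bigl\||\sigma_h-\sigma(g)|\,du^i\bigr\|_{L^2}.
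\]
The right hand side tends to zero by dominated convergence. By (F2), $u^i_h\to u^i$ locally uniformly on $\mathring N$, and locally in $\Cscr^1$ on $\mathring N\setminus\Gamma$. By Schauder estimates the convergence is locally smooth on $\mathring N\setminus(\Gamma\cup Z)$.

In particular, $\Pcal_{g_h}(u^i_h)\to\Pcal_g(u^i)$. For large $k$ there are therefore unique numbers $t^i_h$, tending to zero, such that
\[
	f_h=u^0_h-\sum_{i=1}^dt^i_h\,u^i_h\qquad\text{satisfies}\qquad\Pcal_{g_h}(f_h)=0.
\]
The functions $f_h$ converge to $f$ in all the senses just described.

Let $f^*_h$ be the conjugate of $f_h$ with respect to (\ref{eq:h}) on a disc slightly larger than $D$, normalized to have the same mean as $f^*$. Then $f^*_h\to f^*$ in $W^{1,2}$. Since
\[
	df_h=|\sigma_h|^{-2}\bigl(\psi_h\,df^*_h-\rho_h\,d^cf^*_h\bigr),
\]
the function $f_h^*$ also solves a uniformly elliptic equation in divergence form. By (F2), the $K$-quasiregular maps $\zeta_h=f_h+\imath f^*_h$ converge to $\zeta=f+\imath f^*$ uniformly on $D$.

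\smallskip
\noindent{\em Step 2: The new immersion.}
Let $\phi_h=\lambda(g_h)\,\di f_h$ on $M_1\setminus Z$. Its real part is closed by Proposition \ref{prop:height}, and $\phi_h\to\di X$ locally smoothly on $M_1\setminus(\Gamma\cup Z)$.

Let $\Delta\Subset M_1\setminus\Gamma$ be a small coordinate disc centered at a point $z_0\in Z$, and write $\phi_h=m_h\,\ell(g_h)\,dz$ on $\Delta\setminus\{z_0\}$. The equation $P_{g_h}f_h=0$ shows that (F1) applies to $(f_h)_z$. This function vanishes at $z_0$, so it is $O(|z-z_0|)$. The map $g_h$ has a simple zero or pole at $z_0$, so $\lambda(g_h)=O(|z-z_0|^{-1})$. Thus $m_h$ is bounded. It therefore satisfies (\ref{eq:m}), with $g_h$ in place of $g$, across $z_0$, and hence it is smooth on $\Delta$.

The coefficients of these equations converge smoothly. By (F1) and the maximum principle, $\sup_\Delta|m_h|$ is at most a fixed multiple of $\sup_{b\Delta}|m_h|$. Interior estimates now show that $\phi_h\to\di X$ smoothly near $z_0$ as well.

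The periods of $\Re\phi_h$ vanish by Step 1, so $2\Re\phi_h=dX_h$ for a smooth map $X_h\colon M_1\to\R^3$. We choose the constants of integration so that $\langle X_h,\be\rangle=f_h$ and $X_h\to X$ at one interior point of $M$. Then $X_h\to X$ smoothly on compact subsets of $M\setminus I$. For large $k$ this gives (i) and (ii), and it shows that $X_h$ is a nonflat immersion on $M\setminus\mathring D$.

On $D$ the coefficients of (\ref{eq:h}) are smooth, because $g$ and $g_h$ omit $\pm\be$ there. In a holomorphic coordinate near $D$ we thus have $|(f_h)_{z\bar z}|\le C_h|(f_h)_z|$ for some constant $C_h$. By (F1), the number of zeros of $(f_h)_z$ in $D$ equals its winding number along $bD$. Since $bD\cap\Gamma=\emptyset$, for large $k$ this equals the winding number of $f_z$, which has no zeros in $D$. Hence $\phi_h$ has no zeros on $D\cap M_1$. By Lemma \ref{lem:gauss}, $X_h$ is an $A$-minimal immersion of $M$.

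\smallskip
\noindent{\em Step 3: Property (iii).}
Put $c_0=1/(4C_0^2)$. By (\ref{eq:T}), every tangent vector $v$ at a point of $D\cap M_1$ satisfies
\[
	|dX_h(v)|\ge C_0^{-1}|d\zeta_h(v)|,\qquad |d\zeta(v)|\ge C_0^{-1}\theta\,|dX(v)|.
\]
Choose $r\in(0,\epsilon)$ so small that the following hold:
\begin{itemize}
\item each closed $\dist_X$-ball of radius $r$ in $M$ either lies in $D$ or misses a fixed neighborhood of $I$;
\item $|\zeta(p)-\zeta(q)|\ge\theta r/(2C_0)$ whenever $p,q\in D\cap M$ and $\dist_X(p,q)=r$.
\end{itemize}
Consider a path in such a ball, from its center to a point at distance $r$. For large $k$, its $X_h$-length is at least $c_0\theta r$. If the ball lies in $D$, this follows from the uniform convergence $\zeta_h\to\zeta$. Otherwise it follows from the $\Cscr^1$ convergence $X_h\to X$. Any path from $p$ to $q$ contains at least $\dist_X(p,q)/r-1$ consecutive subpaths of this kind, and (iii) follows.

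\smallskip
\noindent{\em Step 4: The choice of $h$.}
Fix $k$ so large that for every $h\in\Hcal_k$ the above conclusions hold and $|\zeta_h-\zeta|<\frac14\diam\zeta(D)$ on $D$. Choose smoothly bounded closed discs $Q$ and $Q'$ with
\[
	I\subset\mathring Q,\qquad Q\subset\mathring Q',\qquad Q'\subset W_k\cap\mathring D\cap M_1 .
\]
We claim that there is $t>0$ such that $\diam\zeta_h(\gamma)\ge t$ for every $h\in\Hcal_k$ and every path $\gamma\subset Q$ joining $bQ$ to $I$. If not, (F3) gives a limit of maps $\zeta_h$ on $\mathring D$ which is constant on a continuum joining $bQ$ to $I$. This limit is quasiregular, and it is nonconstant by the choice of $k$. That contradicts (F3).

If $|g_h|\le1$ on $Q'$, then $\sigma(g_h)$ has a uniformly bounded H\"older norm near $Q$. By (F2) we get $|d\zeta_h|\le C_2$ on $Q$, with $C_2$ independent of such $h\in\Hcal_k$.

Let $n\in\Sigma^*$ be a point close to $\be$, and let $s\in\C\setminus\{0\}$ be its coordinate. The complement of the compact set $(N\setminus W_k)\cup Q'$ has no relatively compact component in $R$. By Runge's theorem on $R$, there is $h\in\Hcal_k$ which approximates a branch of $\log(s/g)$ on $Q'$ so well that $|g_h|\le1$ and $\|T(g_h)-T(n)\|\le1$ on $Q'$. By (\ref{eq:T}), the oscillation of $X_h-T(n)\zeta_h$ on $Q$ is then bounded by a constant $C_3$ independent of $n$. For every path $\gamma$ as above we obtain
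\[
	\diam X_h(\gamma)\ge\frac{t}{C_0\,|n\times\be|}-C_3 .
\]
This exceeds $\Lambda$ if $n$ is close enough to $\be$. Since $Q\cap M\subset U$, the immersion $\wt X=X_h$ satisfies (iv).
\end{proof}

\section{Attaching arcs to $A$-minimal surfaces}\label{sec:arcs}

The following lemma will be used to change the topology of a surface and to move individual boundary points.

\begin{lemma}\label{lem:arcs}
Let $M$ be a compact bordered domain in an open surface $R$. Let $\Gamma\subset R\setminus\mathring M$ be a union of finitely many disjoint smooth compact arcs, each meeting $bM$ transversely at one or both endpoints and nowhere else. Let $X$ be a smooth immersion of a neighborhood of $M\cup\Gamma$ which is $A$-minimal near $M$. Then there is an $A$-minimal immersion of a smaller neighborhood of $M\cup\Gamma$ which approximates $X$ on $M$, and whose $1$-jet approximates that of $X$ along $\Gamma$, as closely as desired.
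\end{lemma}

\begin{proof}
Let $H(u)$ be the left hand side of (\ref{eq:A}) for the normal graph $X+ug$. This is a quasilinear elliptic operator. In coordinates $(s,t)$ with $\Gamma\subset\{t=0\}$, the equation $H(u)=0$ can be solved for $u_{tt}$. The conditions $u=u_t=0$ on $\{t=0\}$ therefore determine a formal power series solution in $t$, and its coefficients vanish near $M$. Realize this series by Borel's lemma, and replace $X$ by the corresponding graph. We may thus assume that $H(0)$ vanishes near $M$, and to infinite order along $\Gamma$.

Let $N$ be a connected smoothly bounded compact neighborhood of $M\cup\Gamma$ on which $X$ is an immersion. For every $k\ge0$ and $0<\alpha<1$, the linearization $H'(0)\colon\Cscr^{k+2,\alpha}(N)\to\Cscr^{k,\alpha}(N)$ is onto. Indeed, by the Fredholm alternative for the Dirichlet problem, its range would otherwise be annihilated by a nonzero smooth solution $v$ of the adjoint equation with $v=0$ on $bN$. Green's formula shows that the normal derivative of $v$ also vanishes. Extending $v$ by zero contradicts (F4).

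Let $\chi_\delta$ be a standard cutoff function which equals $1$ near $\Gamma$ and is supported in its $\delta$-neighborhood. Then $\chi_\delta H(0)\to0$ smoothly as $\delta\to0$. The implicit function theorem gives functions $u_\delta\to0$ in $\Cscr^{k+2,\alpha}(N)$ with $H(u_\delta)=(1-\chi_\delta)H(0)$. The right hand side vanishes near $M\cup\Gamma$, so $X+u_\delta g$ is smooth and $A$-minimal there.
\end{proof}

\begin{remark}\label{rem:nonflat}
Every $A$-minimal immersion of $M$ can be approximated by nonflat ones. To see this, apply Lemma \ref{lem:arcs} to an extension whose normal is nonconstant along one attached arc. The new Gauss map is holomorphic and nonconstant, so it is nonconstant on $M$.
\qed
\end{remark}

Suppose that an arc $\Gamma$ is attached to $M$ at a single point $p$, and that $X$ is $A$-minimal near $M\cup\Gamma$. There is a diffeomorphism $\Psi$ from $M$ onto the union of $M$ with a thin strip around $\Gamma$ with the following properties: it is the identity outside a small neighborhood $O$ of $p$, it maps $O$ into a given neighborhood of $\Gamma$, and it takes $p$ to the free endpoint of $\Gamma$. We say that $X\circ\Psi$ is obtained by {\em stretching $X$ along $\Gamma$}.

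\section{Complete bounded $A$-minimal surfaces}\label{sec:complete}

Here we prove Theorem \ref{th:complete}. The next lemma is the anisotropic counterpart of the inductive step in \cite{N} and \cite[Sec.\ 4]{ADFL}: the intrinsic radius grows by $\delta$, while the square of the extrinsic error grows by $\delta^2$.

\begin{lemma}\label{lem:pyth}
Let $X\colon M\to\R^3$ be a nonflat $A$-minimal immersion of a compact bordered surface, let $Y\colon M\to\R^3$ be continuous, and let $p_0\in\mathring M$. Assume that
\[
	|X-Y|<r\ \text{ on } M,\qquad \dist_X(p_0,bM)>d\ge0 .
\]
Given $\delta>0$ and a compact set $K\subset\mathring M$, we can approximate $X$ on $K$ by nonflat $A$-minimal immersions $\wt X\colon M\to\R^3$ satisfying
\[
	|\wt X-Y|<\sqrt{r^2+\delta^2}\ \text{ on } M,\qquad \dist_{\wt X}(p_0,bM)>d+\delta .
\]
\end{lemma}

\begin{proof}
Enlarge $K$ to the complement of a thin open collar, so that $p_0\in\mathring K$ and $\dist_X(p_0,bK)>d$. Let $r_0=\max_M|X-Y|<r$, and choose $\eta>0$ such that
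\begin{equation}\label{eq:eta}
	\sqrt{r_0^2+2r_0\eta+(\delta+\eta)^2}+2\eta<\sqrt{r^2+\delta^2}.
\end{equation}
Divide $bM$ into compact arcs $\alpha_1,\ldots,\alpha_m$ on which $X$ and $Y$ oscillate by less than $\eta$. Let $x_j$ and $y_j$ be their values at one point of $\alpha_j$, and put $r_j=|x_j-y_j|\le r_0$. Since $g(bM)$ has measure zero, there are unit vectors $\be_j$ and a number $\theta>0$ such that
\begin{equation}\label{eq:open}
	|X-x_j|<\eta,\quad |Y-y_j|<\eta,\quad |x_j-y_j-r_j\be_j|<\eta,\quad |g\times\be_j|>\theta
	\qquad\text{on }\alpha_j .
\end{equation}
Choose $\Lambda$ with $(c_0\theta)^m\Lambda>d+\delta+1$.

At each endpoint $p$ of the arcs $\alpha_j$, attach an arc outside $M$ which stays in a very small neighborhood of $p$ and has $X$-length greater than $\Lambda+1$. Stretch $X$ along these arcs, and call the result $X$ again. If the neighborhoods are small, (\ref{eq:open}) and the inequality $|X-Y|<r$ persist. If the strips are thin, all endpoints are now at distance greater than $\Lambda$ from $p_0$. Hence there are compact arcs $I_j$ in the interiors of the $\alpha_j$ such that
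\[
	\dist_X(p_0,q)>\Lambda\qquad\text{for all } q\in bM\setminus(I_1\cup\cdots\cup I_m).
\]

Choose pairwise disjoint closed half-discs $U_j\subset M\setminus K$ such that $U_j$ is a neighborhood of $I_j$ in $M$, meets $bM$ along its diameter $J_j$, and is so thin that (\ref{eq:open}) holds on $U_j$. Apply Proposition \ref{prop:main} successively for $j=1,\ldots,m$ to the arc $I_j$, the relative interior of $U_j$, and the vector $\be_j$. Before the $j$-th step we perturb $\be_j$ slightly, so that $\pm\be_j$ are regular values of the current Gauss map. The $j$-th step changes the immersion as little as we wish outside $U_j$, so we obtain a nonflat $A$-minimal immersion $X'$ such that
\begin{itemize}
\item[(a)] $X'$ approximates $X$ outside the relative interiors of the $U_j$,
\item[(b)] $|\langle X'-x_j,\be_j\rangle|<\eta$ on $U_j$, and
\item[(c)] $\dist_{X'}(p_0,bM)>d+\delta$.
\end{itemize}
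Here (c) follows from (iv) for points of the arcs $I_j$. For the other boundary points it follows from $m$ applications of (iii) and the choice of $\Lambda$.

It remains to cut off the parts which have moved too far. Let
\[
	E_j=\{q\in U_j:|X'(q)-x_j|\ge\delta+\eta\}.
\]
By (a) we have $|X'-x_j|<\eta$ on the semicircle bounding $U_j$, so $E_j$ misses it. A path from $p_0$ to $E_j$ has length greater than $d$ before it leaves $K$, and length at least $\delta$ between this semicircle and $E_j$. Together with (c) this gives
\begin{equation}\label{eq:far}
	\dist_{X'}(p_0,\,bM\cup E_1\cup\cdots\cup E_m)>d+\delta .
\end{equation}

Every component of $E_j$ meets $J_j$. Otherwise some nonempty compact, relatively open subset of $E_j$ would miss $J_j$, and $|X'-x_j|^2$ would have an interior local maximum, contrary to Lemma \ref{lem:max}. Thus $E_j\cup J_j$ is connected. Following the boundary of a thin neighborhood of this set, we find a smooth arc $J_j'\subset U_j\setminus E_j$ which agrees with $J_j$ near its endpoints, lies as close to $E_j\cup J_j$ as we wish, and separates $E_j$ from the semicircle.

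Cutting $M$ along the arcs $J'_j$ leaves a domain $M'\supset K$. There is a diffeomorphism $\Psi\colon M\to M'$ which is the identity outside the $U_j$ and maps $U_j$ into $U_j\setminus E_j$. Set $\wt X=X'\circ\Psi$. The distance estimate follows from (\ref{eq:far}). Outside the $U_j$ we have $|\wt X-Y|<r$ by (a). On $U_j$ we have $\wt X=x_j+v$ with $|v|<\delta+\eta$ and $|\langle v,\be_j\rangle|<\eta$. By (\ref{eq:open}) and (\ref{eq:eta}),
\[
	|\wt X-Y|\le|r_j\be_j+v|+2\eta<\sqrt{r^2+\delta^2}. \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:radius}
Let $X\colon M\to\R^3$ be a nonflat $A$-minimal immersion of a compact bordered surface, $p_0\in\mathring M$, and $\epsilon,\Lambda>0$. On any compact subset of $\mathring M$ we can approximate $X$ by nonflat $A$-minimal immersions $\wt X\colon M\to\R^3$ with $|\wt X-X|<\epsilon$ on $M$ and $\dist_{\wt X}(p_0,bM)>\Lambda$.
\end{corollary}

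\begin{proof}
Apply Lemma \ref{lem:pyth} $k$ times with the fixed map $Y=X$ and with $\delta=\epsilon/\sqrt{2k}$, starting from $r=\epsilon/\sqrt2$ and $d=0$. The final error is less than $\epsilon$. The final distance exceeds $\epsilon\sqrt{k/2}$, which is greater than $\Lambda$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:complete}]
By Remark \ref{rem:nonflat} we may assume that $X_0=X$ is nonflat. Fix $p_0\in\mathring M$ and $\epsilon>0$. Using Corollary \ref{cor:radius}, we choose inductively nonflat $A$-minimal immersions $X_j$ of $M$ and compact domains $K_1\Subset K_2\Subset\cdots$, containing $p_0$ and exhausting $\mathring M$, such that
\[
	|X_j-X_{j-1}|<2^{-j}\epsilon\ \text{ on } M,\qquad \dist_{X_j}(p_0,bK_j)>j .
\]
At each step, $X_{j+1}$ may be taken as close to $X_j$ on $K_j$ as we wish. The sequence converges uniformly on $M$ to a continuous map $\wt X$ with $|\wt X-X|<\epsilon$. If the approximations are close enough, it also converges smoothly on compact subsets of $\mathring M$, and $|d\wt X(v)|\ge\frac12|dX_j(v)|$ for all tangent vectors $v$ over $K_j$. Then $\wt X$ is an $A$-minimal immersion of $\mathring M$ with $\dist_{\wt X}(p_0,bK_j)>j/2$ for all $j$. Hence it is complete.
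\end{proof}

\section{Proper $A$-minimal surfaces in convex domains}\label{sec:proper}

For Theorem \ref{th:proper} we must push the boundary of a surface out of one convex set without letting the surface return to a smaller one. As in \cite{AL1,AL2}, we first move finitely many boundary points, and then move the arcs between them while keeping one coordinate almost fixed.

\begin{lemma}\label{lem:push}
Let $B\Subset B'\Subset B''$ be nonempty bounded convex domains in $\R^3$. Let $X\colon M\to B'$ be a nonflat $A$-minimal immersion of a compact bordered surface, and let $K\subset\mathring M$ be a compact set with $X(M\setminus\mathring K)\cap\overline B=\emptyset$. Then $X$ can be approximated on $K$ by nonflat $A$-minimal immersions $\wt X\colon M\to B''$ such that
\[
	\wt X(M\setminus\mathring K)\cap\overline B=\emptyset,\qquad \wt X(bM)\cap\overline{B'}=\emptyset .
\]
\end{lemma}

\begin{proof}
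We may enlarge $K$ to the complement of an open collar. For a unit vector $\be$ consider the half-spaces
\[
	H(\be)=\{x:\langle x,\be\rangle>\sup\nolimits_B\langle\cdot,\be\rangle\},\qquad
	H''(\be)=\{x:\langle x,\be\rangle>\sup\nolimits_{B''}\langle\cdot,\be\rangle\}.
\]
By convexity we can divide $bM$ into compact arcs $\alpha_1,\ldots,\alpha_m$ and find unit vectors $\be_j$ such that $X(\alpha_j)\subset H(\be_j)$.

Let $p$ be a common endpoint of $\alpha_i$ and $\alpha_j$. The convex set $H(\be_i)\cap H(\be_j)$ contains $X(p)$, so $\be_i\ne-\be_j$. The ray from $X(p)$ in the direction $\be_i+\be_j$ stays in this set and enters $H''(\be_i)\cap H''(\be_j)$. Attach an arc to $M$ at $p$. Extend $X$ to a smooth immersion near this arc which maps the arc into $H(\be_i)\cap H(\be_j)$ and its free endpoint into $H''(\be_i)\cap H''(\be_j)$.

Do this at every endpoint, apply Lemma \ref{lem:arcs}, and stretch along the attached arcs. We call the result $X$ again. It still satisfies $X(K)\subset B'$, $X(M\setminus\mathring K)\cap\overline B=\emptyset$, and $X(\alpha_j)\subset H(\be_j)$. In addition, there are now compact arcs $I_j$ in the interiors of the $\alpha_j$ with
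\[
	X\bigl(\overline{\alpha_j\setminus I_j}\bigr)\subset H''(\be_j).
\]

Choose relatively open neighborhoods $U_j$ of $I_j$ with pairwise disjoint closures in $M\setminus K$, such that $X(\overline U_j)\subset H(\be_j)$ and $\overline U_j\cap\alpha_i=\emptyset$ for $i\ne j$. Apply Proposition \ref{prop:main} successively to $I_j$, $U_j$ and $\be_j$, with $\Lambda>\diam B''+1$. As before, we perturb $\be_j$ slightly before the $j$-th step so that the hypotheses hold.

By (i) and (ii), the resulting immersion $X'$ approximates $X$ on $K$ and satisfies
\[
	X'(M\setminus\mathring K)\cap\overline B=\emptyset,\qquad X'(\alpha_j\setminus I_j)\subset H''(\be_j).
\]
By (iv), the image of every path from $K$ to $I_j$ leaves $B''$. Hence the image of every path from $K$ to $bM$ leaves $B''$.

Choose a smooth function $\varphi$ on $\R^3$ with positive definite Hessian such that $\varphi<0$ on $\overline{B'}$, $\{\varphi\le0\}\subset B''$, and $0$ is a regular value of $\varphi\circ X'$. Let $M'$ be the component of $\{\varphi\circ X'\le0\}$ containing $K$. It is a smoothly bounded compact domain in $\mathring M$. By Lemma \ref{lem:max}, every component of $M\setminus M'$ meets $bM$. So each annulus of the collar $M\setminus K$ contains exactly one such component, and $M'\setminus\mathring K$ is a union of annuli. There is therefore a diffeomorphism $\Psi\colon M\to M'$ which is the identity near $K$. The map $\wt X=X'\circ\Psi$ has the required properties.
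\end{proof}

\begin{proof}[Proof of Theorem \ref{th:proper}]
The first statement follows from the second, applied to a flat immersion of a disc $M\subset R$. So let $X_1\colon M\to\Omega$ be given. By Remark \ref{rem:nonflat} we may assume that it is nonflat. Fix $p_0\in\mathring M$.

Exhaust $\Omega$ by bounded convex domains $B_1\Subset B_2\Subset\cdots$ such that $X_1(M)\subset B_2$ and $X_1(bM)\cap\overline B_1=\emptyset$. (A small ball will do for $B_1$.) Exhaust $R$ by connected smoothly bounded compact domains $M=M_1\Subset M_2\Subset\cdots$ whose complements have no relatively compact components. Then $M_{j+1}$ is a regular neighborhood of $M_j\cup\Gamma_j$, where $\Gamma_j$ is a finite, possibly empty, union of disjoint arcs attached to $M_j$ at both ends.

We construct nonflat $A$-minimal immersions $X_j\colon M_j\to B_{j+1}$ with $X_j(bM_j)\cap\overline B_j=\emptyset$, such that $X_{j+1}$ approximates $X_j$ on $M_j$ as closely as desired and
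\begin{equation}\label{eq:induction}
	X_{j+1}(M_{j+1}\setminus\mathring M_j)\cap\overline B_j=\emptyset,\qquad
	\dist_{X_{j+1}}(p_0,bM_{j+1})>j .
\end{equation}

Assume that $X_j$ has been found. The shell $B_{j+1}\setminus\overline B_j$ is connected and contains $X_j(bM_j)$. Hence $X_j$ extends to a smooth immersion near $M_j\cup\Gamma_j$ which maps $\Gamma_j$ into the shell. Apply Lemma \ref{lem:arcs}, and precompose with a diffeomorphism of $M_{j+1}$ onto a thin neighborhood of $M_j\cup\Gamma_j$ which fixes $M_j$. This gives an $A$-minimal immersion $M_{j+1}\to B_{j+1}$ which approximates $X_j$ on $M_j$ and maps $M_{j+1}\setminus\mathring M_j$ into the shell.

Lemma \ref{lem:push}, applied with $K=M_j$ and the domains $B_j\Subset B_{j+1}\Subset B_{j+2}$, moves its boundary out of $\overline B_{j+1}$. Finally, Corollary \ref{cor:radius} with a small $\epsilon$ makes the distance from $p_0$ to the boundary greater than $j$ and preserves the other conditions. This defines $X_{j+1}$.

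If the approximations are close enough, the sequence $X_j$ converges smoothly on compact sets to an $A$-minimal immersion $X\colon R\to\R^3$ which approximates $X_1$ on $M$. We may also arrange that, for every $j$, the limit maps $M_j$ into $B_{j+1}$ and satisfies (\ref{eq:induction}) in place of $X_{j+1}$. Thus $X(R)\subset\Omega$. The first condition in (\ref{eq:induction}) gives $X^{-1}(\overline B_j)\subset M_j$, so $X\colon R\to\Omega$ is proper. The second shows that $X$ is complete.
\end{proof}

The cutting in Lemmas \ref{lem:pyth} and \ref{lem:push} changes the complex structure in which the Gauss map is holomorphic. For minimal surfaces this is avoided by the Riemann--Hilbert method \cite{ADFL}.

\begin{question}
Is every bordered Riemann surface the complex structure, in the sense of Lemma \ref{lem:gauss}, of a complete bounded $A$-minimal surface?
\end{question}

\begin{thebibliography}{99}

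\bibitem{Alarcon} A.\ Alarc\'on, Compact complete minimal immersions in $\R^3$. Trans.\ Amer.\ Math.\ Soc.\ {\bf 362} (2010), 4063--4076.

\bibitem{ADFL} A.\ Alarc\'on, B.\ Drinovec Drnov\v sek, F.\ Forstneri\v c, F.\ J.\ L\'opez, Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves. Proc.\ London Math.\ Soc.\ {\bf 111} (2015), 851--886.

\bibitem{AFL} A.\ Alarc\'on, F.\ Forstneri\v c, F.\ J.\ L\'opez, Minimal surfaces from a complex analytic viewpoint. Springer, 2021.

\bibitem{AL1} A.\ Alarc\'on, F.\ J.\ L\'opez, Minimal surfaces in $\R^3$ properly projecting into $\R^2$. J.\ Differential Geom.\ {\bf 90} (2012), 351--381.

\bibitem{AL2} A.\ Alarc\'on, F.\ J.\ L\'opez, Null curves in $\C^3$ and Calabi--Yau conjectures. Math.\ Ann.\ {\bf 355} (2013), 429--455.

\bibitem{AM} S.\ Aryan, A.\ D.\ McWeeney, On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions. arXiv:2602.16048.

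\bibitem{AIM} K.\ Astala, T.\ Iwaniec, G.\ Martin, Elliptic partial differential equations and quasiconformal mappings in the plane. Princeton University Press, 2009.

\bibitem{Calabi} E.\ Calabi, Problems in differential geometry. In: Proceedings of the United States--Japan Seminar in Differential Geometry (Kyoto, 1965), Nippon Hyoronsha, 1966, p.\ 170.

\bibitem{Hyp} Calabi's conjectures for hypersurfaces. Preprint, arXiv:2612.41446.

\bibitem{CM} T.\ H.\ Colding, W.\ P.\ Minicozzi II, The Calabi--Yau conjectures for embedded surfaces. Ann.\ of Math.\ {\bf 167} (2008), 211--243.

\bibitem{FMM} L.\ Ferrer, F.\ Mart\'in, W.\ H.\ Meeks III, Existence of proper minimal surfaces of arbitrary topological type. Adv.\ Math.\ {\bf 231} (2012), 378--413.

\bibitem{Finn} R.\ Finn, On equations of minimal surface type. Ann.\ of Math.\ {\bf 60} (1954), 397--416.

\bibitem{GT} D.\ Gilbarg, N.\ S.\ Trudinger, Elliptic partial differential equations of second order, 2nd ed. Springer, 1983.

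\bibitem{Hormander} L.\ H\"ormander, The analysis of linear partial differential operators III. Springer, 1985.

\bibitem{Jenkins} H.\ B.\ Jenkins, On two-dimensional variational problems in parametric form. Arch.\ Rational Mech.\ Anal.\ {\bf 8} (1961), 181--206.

\bibitem{JX} L.\ P.\ Jorge, F.\ Xavier, A complete minimal surface in $\R^3$ between two parallel planes. Ann.\ of Math.\ {\bf 112} (1980), 203--206.

\bibitem{KP} M.\ Koiso, B.\ Palmer, Geometry and stability of surfaces with constant anisotropic mean curvature. Indiana Univ.\ Math.\ J.\ {\bf 54} (2005), 1817--1852.

\bibitem{Lax} P.\ D.\ Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations. Comm.\ Pure Appl.\ Math.\ {\bf 9} (1956), 747--766.

\bibitem{LR} F.\ J.\ L\'opez, A.\ Ros, On embedded complete minimal surfaces of genus zero. J.\ Differential Geom.\ {\bf 33} (1991), 293--300.

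\bibitem{Malgrange} B.\ Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution. Ann.\ Inst.\ Fourier {\bf 6} (1956), 271--355.

\bibitem{MMN} F.\ Mart\'in, W.\ H.\ Meeks III, N.\ Nadirashvili, Bounded domains which are universal for minimal surfaces. Amer.\ J.\ Math.\ {\bf 129} (2007), 455--461.

\bibitem{MM} F.\ Mart\'in, S.\ Morales, Complete proper minimal surfaces in convex bodies of $\R^3$. Duke Math.\ J.\ {\bf 128} (2005), 559--593.

\bibitem{MN} F.\ Mart\'in, N.\ Nadirashvili, A Jordan curve spanned by a complete minimal surface. Arch.\ Ration.\ Mech.\ Anal.\ {\bf 184} (2007), 285--301.

\bibitem{N} N.\ Nadirashvili, Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces. Invent.\ Math.\ {\bf 126} (1996), 457--465.

\bibitem{Simon} L.\ Simon, Equations of mean curvature type in 2 independent variables. Pacific J.\ Math.\ {\bf 69} (1977), 245--268.

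\bibitem{TXY} H.\ Tan, L.\ Xiao, W.\ Yan, Complete embedded minimal surfaces in solid tori. arXiv:2612.50944.

\bibitem{Vekua} I.\ N.\ Vekua, Generalized analytic functions. Pergamon Press, 1962.

\bibitem{White} B.\ White, Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals. Invent.\ Math.\ {\bf 88} (1987), 243--256.

\end{thebibliography}

\end{document}
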